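# Chern Classes of Projective Modules of Arbitrary Rank

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

This paper concerns a question raised by Mandal in [M]: *which cycles on a noetherian ring are the Chern classes of a projective module of a given rank?* We show that the answer depends only on congruences, with a modulus that is bounded in terms of the dimension. This holds over every noetherian ring in odd rank. In even rank it holds when $-1$ is a sum of a bounded number of squares, and it fails over the real numbers.

There are two parts. Part One (Sections 1–4) compares the special linear group with K-theory, in motivic homotopy theory over $\mathbb Z$. Part Two (Sections 5–7) uses the comparison to construct projective modules.

Rings are commutative. Projective modules are finitely generated and of constant rank. We write $\Gamma(A)=\bigoplus\Gamma^i(A)$ for the graded ring of the $\gamma$-filtration of $K_0(A)$. Chern classes take values in $\Gamma(A)$ or, for a smooth algebra over a field, in the Chow ring.

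### Discussion on Part One (Sections 1–4)

The main result (3.1) of this part says that *over $\mathbb Z$, for odd $r$, the motivic space $BSL_r$ is rationally the product of the parts of K-theory of weights $2,\dots,r$. For even $r$, the same is true at all points whose residue field is not formally real.*

Over a field that is not formally real, this is due to Asok, Fasel and Hopkins [AFH2], and we borrow their use of Suslin's matrices. Their proof rests on Morel's theory of homotopy sheaves [Mo], which needs a base field. Our substitute is (1.3): *over $\mathbb Z$, the degree maps of a double suspension are invertible on rational homotopy groups.* Section 2 compares degree maps with power maps in all residue characteristics. Formally real residue fields are treated in Section 4, using two theorems of Bachmann.

### Discussion on Part Two (Sections 5–7)

Our main theorem (7.1) is the following. *Let $A$ be a noetherian ring of dimension at most $d$, and let $P$ be a projective $A$-module of rank $r$. Assume that $r$ is odd, or that $-1$ is a sum of $s$ squares in $A$. Then, for arbitrary cycles $y_i\in\Gamma^i(A)$, there is a projective $A$-module $Q$ of rank $r$ with*
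$$c_i(Q)=c_i(P)+Ny_i\qquad(1\le i\le r).$$
*The positive integer $N$ depends only on $d$ in the first case, and only on $d$ and $s$ in the second. The same holds in the Chow ring when $A$ is smooth over a field.*

The ring may be singular or of mixed characteristic, and no inequality between $r$ and $d$ is assumed. Example (5.2) shows that in every even rank some hypothesis on $A$ is necessary.

Over an algebraically closed field there is a consequence with no multiplier (7.3): *on a smooth affine variety, whether given cycles are the Chern classes of a projective module of rank $r$ depends only on their classes modulo algebraic equivalence.* For zero cycles and $r=d$, this is a theorem of Murthy [Mu]. We also obtain complete intersection results in all heights (7.4). For instance, *every algebraically trivial cycle on such a variety is the class of a smooth zero locus of a section of a vector bundle.*

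Earlier work on the question is mostly confined to small dimension or large rank.

- Mohan Kumar and Murthy [MM] settled smooth threefolds over algebraically closed fields. See [L] for other fields and [AFH1] for fourfolds.
- Fasel and Yakerson [FY] treat singular surfaces and threefolds.
- Mandal [M, 8.3] works over Cohen–Macaulay rings. He prescribes classes of codimension at least $d/2$ that come from special locally complete intersection ideals.

Two results reach small rank. For smooth varieties over a field that is not formally real, realization up to unspecified multiples can be deduced from [AFH2] by obstruction theory. Asok, Bachmann and Hopkins [ABH] announce that algebraic and topological bundles agree on even cellular smooth complex affine varieties. Together with the reduction in Section 7, this would give another approach to (7.1) for $\mathbb C$-algebras.

We do not compute $N$, and we do not determine which residue classes modulo $N$ occur.

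# Part One: Sections 1–4
# The Special Linear Group and K-Theory

## 1. Degree Maps of Suspensions

**Notations and Facts 1.1.** Let $\mathcal H(\Lambda)$ be the $\infty$-category of $\mathbb A^1$-invariant Nisnevich sheaves of spaces on smooth $\Lambda$-schemes [MV]. Put $\mathcal H=\mathcal H(\mathbb Z)$. In Part One, schemes and classifying spaces are regarded as objects of these categories, and colimits are formed there.

a) The letter $R$ denotes the henselization of a local ring of a smooth $\mathbb Z$-scheme, and $Y(R)$ denotes the corresponding stalk of $Y\in\mathcal H$. By continuity [H2, Appendix C], this is the space of global points of the pullback of $Y$ to $\mathcal H(R)$. So maps that become homotopic over $R$ agree on $\pi_jY(R)$.

b) Colimits in $\mathcal H$ are stable under pullback [H1, 3.15].

c) Fix $R$ and $j$. There is an integer $L$ such that $\pi_j\big((\Sigma^pW)(R)\big)=0$ for all $p>L$ and all pointed $W\in\mathcal H$. This is a weak form of the connectivity theorem of Bouis and Kundu [BK, 3.9].

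The next lemma is classical in topology. For motivic spaces see [DH].

**Lemma 1.2.** *Let $A,B\in\mathcal H$ be pointed, and put $\Omega=\Omega\Sigma B$. The fibre of the projection $\Sigma A\vee\Sigma B\to\Sigma B$ is*
$$\Sigma A\ \vee\ \Sigma(A\wedge B\wedge\Omega_+),$$
*naturally in $A$. The first summand maps to $\Sigma A\vee \Sigma B$ by the inclusion.*

*Proof.* By (1.1 b), the fibre is the pushout of $\Sigma A\times\Omega\leftarrow\Omega\to *$. This is $\Sigma A\wedge\Omega_+\simeq\Sigma A\vee(A\wedge\Sigma\Omega)$.

Now pull back the pushout square that defines $\Sigma B$ along $*\to\Sigma B$. This presents $*$ as a pushout of $\Omega\leftarrow B\times\Omega\to\Omega$, in which one map is the projection. Parallel maps in a pushout square have the same cofibre. Hence $\Sigma\Omega\simeq\Sigma B\wedge\Omega_+$. ∎

For a suspension $Y$, let $[m]:Y\to Y$ be the $m$-fold sum of the identity.

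**Theorem 1.3.** *Let $Y\in\mathcal H$ be a double suspension, and let $j,m\ge1$. Then $[m]$ induces an automorphism of $(\pi_jY(R))^{ab}\otimes\mathbb Q$.*

*Proof.* Take $L$ as in (1.1 c), and let $Y_k$ be the wedge of $k$ copies of $Y$. We claim that $\pi_jY_k(R)$ is generated by the images of the subwedges with at most $L$ summands. The argument follows Gray's proof of the Hilton–Milnor theorem [G].

Say that a map $\Sigma A\to Y_k$ has *level* $\ell$ if $A$ is an $\ell$-fold suspension and the map factors through a subwedge with at most $\ell$ summands. We consider finite families of maps $\Sigma A_a\to Y_k$ with assigned levels $\ell_a$. We begin with the $k$ inclusions, which have level one.

Given such a family, choose $b$ with $\ell_b$ minimal. By (1.2), the fibre of $\bigvee_a\Sigma A_a\to\Sigma A_b$ is the wedge of the spaces
$$\Sigma A_a,\qquad \Sigma\big(A_a\wedge A_b\wedge(\Omega\Sigma A_b)_+\big)\qquad(a\ne b).$$
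By naturality, the second of these maps through $\Sigma A_a\vee\Sigma A_b$. So it has level $\ell_a+\ell_b$, and the displayed spaces form a new finite family. The projection to $\Sigma A_b$ has a section. Hence $\pi_j$ of the old wedge is generated by the images of $\Sigma A_b$ and of the new wedge.

Each step removes a member of minimal level and introduces only members of larger level. After finitely many steps, each of which removes a member of level at most $L$, all levels exceed $L$. The remaining wedge has $\pi_j=0$. This proves the claim.

Write $\Phi(-)=(\pi_j(-)(R))^{ab}\otimes\mathbb Q$ and $u(m)=\Phi([m])$. For $I\subseteq\{1,\dots,k\}$, let $e_I:Y_k\to Y_k$ collapse the summands outside $I$. For $k>L$, the claim gives
$$\sum_I(-1)^{k-|I|}\Phi(e_I)=0,$$
because the terms cancel in pairs on a subwedge that omits an index. Compose this relation with the pinch map $Y\to Y_k$ and the fold map $Y_k\to Y$. We find that the $k$-th difference of $u$ at $0$ vanishes for every $k>L$.

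Since $u(0)=0$, Newton's formula gives $u(m)=\sum_{k=1}^Lm^kp_k$ for certain endomorphisms $p_k$. The identities $u(mm')=u(m)u(m')$ and $u(1)=1$ show that the $p_k$ are orthogonal idempotents with sum $1$. Therefore $u(m)$ is invertible. ∎

## 2. The Power Maps

Put $T=\mathbb A^1/(\mathbb A^1-0)\simeq\mathbb P^1\simeq\Sigma\mathbb G_m$. Over a noetherian local ring $\Lambda$, let $E$ be the image of $[T,T]$ in $[\Sigma T,\Sigma T]$. It is a ring. Let $\mu_m\in E$ be the class of $z\mapsto z^m$. For a unit $u$, let $\langle u\rangle\in E$ be the class of $z\mapsto uz$.

Over fields, the following relations are due to Morel [Mo].

**Lemma 2.1.** *In $E$ we have:*

(1) $\langle u\rangle\langle v\rangle=\langle uv\rangle$ *and* $\langle u^2\rangle=1$;

(2) $\mu_m=1+\langle-1\rangle\mu_{m-1}$ *for* $m\ge2$;

(3) $1+\langle b\rangle=\langle1+b\rangle(1+\langle b\rangle)$ *whenever $b$ and $1+b$ are units.*

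*Proof.* Freely homotopic pointed maps have homotopic suspensions. Also, $SL_2(\Lambda)$ is generated by elementary matrices. So the class of a self-map of $\mathbb P^1$ is unaffected by $SL_2(\Lambda)$ acting on the source or the target. This gives (1).

Suppose that $\varphi:\mathbb P^1\to\mathbb P^1$ vanishes exactly along two disjoint sections $a_1,a_2$ of $\mathbb A^1$. Write $\varphi=u_i(z)(z-a_i)^{m_i}$ near $a_i$, with $u_i$ a unit. We claim that the class of $\varphi$ is
$$\langle u_1(a_1)\rangle\mu_{m_1}+\langle u_2(a_2)\rangle\mu_{m_2}.\tag{$*$}$$

The composite of $\varphi$ with $\mathbb P^1\to\mathbb P^1/(\mathbb P^1-0)=T$ factors through
$$c:\mathbb P^1\to\mathbb P^1/(\mathbb P^1-\{a_1,a_2\})\simeq T\vee T.$$
Both components of $c$ are homotopic to the standard equivalence. Since $\Sigma(T\vee T)\to\Sigma(T\times T)$ has a left inverse, $\Sigma c$ is the pinch map. On the $i$-th summand we may replace $u_i(z)$ by $u_i(a_i)$, because the linear homotopy between them is a unit near $a_i\times\mathbb A^1$. This proves $(*)$.

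Monic polynomials of equal degree are homotopic. So (2) follows from $(*)$ applied to $z^{m-1}(z-1)$.

For (3), take $\varphi=z-b/z$ and apply $(*)$ to two fibres, changing coordinates by $SL_2(\Lambda)$. The fibre over $\infty$ is $\{\infty,0\}$, and it gives $1+\langle b\rangle$. The fibre over $1-b$ is $\{1,-b\}$, and it gives $\langle1+b\rangle+\langle(1+b)/b\rangle$. ∎

Smashing with $\mathbb G_m$ lets $E$ act on $T\wedge T$.

**Lemma 2.2.** *Suppose that the residue field of $R$ is not formally real. Then, for some $k$, we have $2^k\langle-1\rangle=2^k$ on $T\wedge T$ over $R$.*

*Proof.* Over a noetherian local ring, let $D$ be the set of units $u$ such that $2^k\langle u\rangle=2^k$ in $E$ for some $k$. It is a group containing the squares. By (2.1)(3), if $a,b\in D$ and $a+b$ is a unit, then $a+b\in D$.

Assume first that the residue characteristic is zero. Write $-1$ as a shortest sum of squares in the residue field. All partial sums are nonzero. Lifting the terms to $R$, we get an element of $D$ with residue $-1$. By Hensel's lemma, $-1\in D$.

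Now let the residue characteristic be $p>0$. It suffices to work over the henselization $\Lambda$ of $\mathbb Z_{(p)}$. Choose a monic cubic $f$ that is irreducible modulo $p$, and put $\Lambda'=\Lambda[z]/(f)$.

The residue of $b=z^2\in\Lambda'$ is not in $\mathbb F_p$. So $1+nb$ and $b+n$ are units for all $n\ge0$. By induction on $n$, they lie in the group $D$ of $\Lambda'$. For $n=4p-1$, their quotient is congruent to $-1$ modulo $4p$. Units congruent to $1$ modulo $4p$ are squares, also when $p=2$. Hence $x=2^k(1-\langle-1\rangle)$ vanishes over $\Lambda'$ for some $k$.

It remains to descend to $\Lambda$. Represent $x$ by a map $x':T\to T$. The map $z^3$ is homotopic to $f$. By purity it therefore factors through
$$\mathbb P^1/(\mathbb P^1-V(f))\simeq T\wedge(\operatorname{Spec}\Lambda')_+ .$$
On $T\wedge(\operatorname{Spec}\Lambda')_+\wedge T$ the map $1\wedge x'$ is null. So $z^3\wedge x'$ is null on $T\wedge T$.

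The matrix $\operatorname{diag}(-1,-1)$ is a product of elementary matrices, so $\langle-1\rangle$ acts in the same way through either factor of $T\wedge T$. Hence, on $T\wedge T$,
$$0=\mu_3x=(2+\langle-1\rangle)x=x.\qquad∎$$

Put $S_n=\mathbb A^n-0\simeq\Sigma^{n-1}\mathbb G_m^{\wedge n}$.

**Proposition 2.3.** *Let $R$ be as in (2.2), let $n\ge3$ and let $j,m\ge1$. The self-map $(x_1^m,x_2,\dots,x_n)$ of $S_n$ induces an automorphism of $(\pi_jS_n(R))^{ab}\otimes\mathbb Q$.*

*Proof.* We have $S_n\simeq T\wedge T\wedge W$ for some $W$, and the given map corresponds to $\mu_m$. Take $k$ as in (2.2). By (2.1)(2),
$$\mu_m\mu_{2^{k+1}}=\mu_{2^{k+1}}\mu_m=2^km(1+\langle-1\rangle)=[2^{k+1}m]$$
on $S_n$ over $R$. Now apply (1.3). ∎

## 3. The Comparison with K-Theory

**Notations and Facts 3.0.**

a) The following results of [AHW1, AHW2] hold over $\mathbb Z$. For smooth affine $X$, the set $[X,BGL_r]$ is the set of isomorphism classes of vector bundles of rank $r$ on $X$. In $\mathcal H$ we have $\Omega BSL_n\simeq SL_n$, and there are fibre sequences
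$$SL_{n-1}\to SL_n\xrightarrow{\,p_n\,}S_n,\qquad BSL_r\to BGL_r\to B\mathbb G_m .$$
Here $p_n$ takes the first column.

Elementary matrices generate the special linear group of a local ring. So the stalks of $SL_n$ are connected, and those of $BSL_n$ are simply connected. By [MV], $\pi_jBSL(R)=K_j(R)$ for $j\ge2$.

b) By Riou [R], the rational K-theory spectrum over $\mathbb Z$ splits into eigenspectra of the Adams operations. Let $K^{(i)}\in\mathcal H$ be the infinite loop space of the summand on which $\psi^k=k^i$. Then $\pi_jK^{(i)}(U)=K_j(U)^{(i)}$, the part of weight $i$ of $K_j(U)\otimes\mathbb Q$. Let $ch_i$ be the projection of K-theory to $K^{(i)}$.

Rationally, $K_0(R)$ has weight zero, $K_1(R)$ has weight one, and the higher groups have weights at least two [So]. In particular,
$$\mathcal K_r=K^{(2)}\times\dots\times K^{(r)}$$
has simply connected stalks.

**Theorem 3.1.** *Suppose that $r$ is odd, or that the residue field of $R$ is not formally real. Then*
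$$f_r=(ch_2,\dots,ch_r):BSL_r\to\mathcal K_r$$
*induces isomorphisms $\pi_jBSL_r(R)\otimes\mathbb Q\to\pi_j\mathcal K_r(R)$ for all $j\geq 2$.*

## 4. Proof of Theorem 3.1

### Residue fields that are not formally real

With (2.3) in hand, we can follow the method of [AFH2].

Let $Q_{2n-1}$ be the quadric $\sum_{i=1}^n x_iy_i=1$. Its projection to $S_n$ is an equivalence. By Suslin's theorem [S], there is a morphism $\alpha_n:Q_{2n-1}\to SL_n$ over $\mathbb Z$ with first column $(x_1^{(n-1)!},x_2,\dots,x_n)$. After multiplication on the right by a constant matrix, it is pointed.

For $j\ge1$, the map $p_n\alpha_n$ is an automorphism of $\pi_jS_n(R)\otimes\mathbb Q$. This is clear for $n=2$, and it is (2.3) for $n\ge3$. Note that $\pi_1S_n(R)$ is abelian, being a quotient of $\pi_1SL_n(R)$.

So the long exact sequences of (3.0 a) split rationally. Let $V_n$ be the image of $\pi_jS_n(R)\otimes\mathbb Q$ under $\alpha_n$. Then, compatibly with stabilization,
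$$\pi_jSL_r(R)\otimes\mathbb Q=\bigoplus_{n=2}^rV_n,\qquad K_{j+1}(R)\otimes\mathbb Q=\bigoplus_{n\ge2}V_n .$$

By Bott periodicity, pointed maps $S_n\to\Omega K^{(i)}$ are classified by $K_0(\mathbb Z)^{(i-n)}$. This group is zero unless $i=n$. Hence $V_n\subseteq K_{j+1}(R)^{(n)}$, and the second decomposition forces equality. This proves (3.1) for these $R$.

### Formally real residue fields

Let $r$ be odd. The remaining rings $R$ are stalks of smooth $\mathbb Q$-schemes, so we work in $\mathcal H(\mathbb Q)$. Let $\mathcal E$ be the subcategory of pointed spaces generated under colimits by the spaces $U_+\wedge\mathbb G_m$, with $U$ smooth. We use two theorems of Bachmann.

**(4.1)** [B2, Theorem 1.3]. In characteristic zero, $\mathbb P^1$-stabilization detects equivalences between $\mathbb A^1$-simply connected objects of $\mathcal E$.

**(4.2)** [B1]. Real realization is an equivalence from rational motivic spectra over $\mathbb Q$ on which $\langle-1\rangle=-1$ to rational spectra.

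Let $S^2_{\mathbb Q}$ be the rationalized simplicial $2$-sphere, and put
$$C=S^2_{\mathbb Q}\wedge\operatorname{cofib}(f_r).$$
We show that $C$ is contractible and then deduce the theorem.

*Step 1: $C$ lies in $\mathcal E$.* The cofibre of $BSL_{n-1}\to BSL_n$ is the Thom space of the tautological bundle, which lies in $\mathcal E$. By induction, $\Sigma BSL_n\in\mathcal E$ for all $n$.

Let $BSL_{\mathbb Q}$ be the telescope of the multiplications by positive integers on the infinite loop space $BSL$. Then $\Sigma BSL_{\mathbb Q}\in\mathcal E$. By (3.0 b), $BSL_{\mathbb Q}$ is the colimit of the $\mathcal K_n$, and so it has $\mathcal K_r$ as a retract. Hence $\Sigma\mathcal K_r$ and $C$ lie in $\mathcal E$. Also, $C$ is $\mathbb A^1$-simply connected, by Morel's connectivity theorem [Mo].

*Step 2: the real realization of $C$ is contractible.* Real realization preserves colimits and finite products. It takes $BSL_r$ to $BSO(r)$, and it takes $BSL_{\mathbb Q}$ to the rationalization of $BSO$. It respects $\psi^2$, which on a bundle $V$ is $V\otimes V-2\Lambda^2V$.

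Therefore the homotopy of the realization of $K^{(i)}$ is the $2^i$-eigenspace of $\psi^2$ in $\pi_*BSO\otimes\mathbb Q$. This is $\pi_{2i}BSO\otimes\mathbb Q$ for even $i$, and zero for odd $i$.

Since $r$ is odd, $\pi_*BSO(r)\otimes\mathbb Q$ maps isomorphically onto the sum of the groups $\pi_{2i}BSO\otimes\mathbb Q$ with $i$ even and $2\le i\le r$. So the realization of $f_r$ is a rational equivalence.

*Step 3: $C$ is contractible.* By the case already proved, $C$ becomes contractible over $\mathbb Q(\sqrt{-1})$. The class $\mu_2=1+\langle-1\rangle$ is represented by $z^2+1$, so it factors through $T\wedge\operatorname{Spec}\mathbb Q(\sqrt{-1})_+$. Hence it acts as zero on the rational spectrum $\Sigma^\infty_{\mathbb P^1}C$. This spectrum vanishes by Step 2 and (4.2). By Step 1 and (4.1), $C$ is contractible.

*Step 4: conclusion.* Suppose that the theorem fails. Let $n$ be the least integer for which the relative homotopy sheaf
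$$M=\pi_n(\mathcal K_r,BSL_r)\otimes\mathbb Q$$
is nonzero. By [Mo], $M$ is strictly $\mathbb A^1$-invariant. The stalks of both spaces are simply connected. So the Hurewicz theorem identifies $M$ with the first nonzero rational homology sheaf of the pair. It follows that
$$\widetilde H^{n+2}(C,M)=\operatorname{Hom}(M,M)\ne0.$$
This contradicts Step 3, and (3.1) is proved. ∎

# Part Two: Sections 5–7
# Prescribing Chern Classes

## 5. Chern Classes and a Real Obstruction

**Notations and Facts 5.1.** Our references are [SGA6], [FL] and [F]. Let $A$ be noetherian of dimension at most $d$.

a) We have $\Gamma^1(A)=\operatorname{Pic}A$, and $\Gamma^i(A)=0$ for $i>d$. The Chern character identifies $K_0(A)\otimes\mathbb Q$, graded by weights, with $\Gamma(A)\otimes\mathbb Q$. Newton's formulas express $c_1,\dots,c_i$ and $ch_1,\dots,ch_i$ rationally in terms of each other.

b) For $y\in\Gamma^i(A)$, there is a projective module $E$ of rank $d$ with
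$$c_i(E)=(i-1)!\,y.$$
Indeed, a representative $\eta\in K_0(A)$ of $(-1)^{i-1}y$ has this Chern class. By Serre's splitting theorem, $\eta=[E]-d$ for some $E$ of rank $d$.

c) If $A$ is smooth over a field, then (a) and (b) also hold for the Chow ring. For (b) one uses Riemann–Roch without denominators [F, 15.3].

d) Let $J_n$ be the scheme of idempotent matrices of size $n+d$ and rank $n$. It is smooth and affine over $\mathbb Z$. A projective $A$-module of rank $n$ is generated by $n+d$ elements, by Forster's theorem. So it is pulled back from the tautological bundle on $J_n$.

The scheme $J_n$ is an affine bundle over a Grassmannian. Hence, for a product $X'$ of such schemes, the groups $K_0(X')$ and $\Gamma(X')$ are torsion free. So is $CH(X'_k)$, for every field $k$.

**Example 5.2.** Let $r$ be even and $a=2r+2$. Let $X$ be the real variety of idempotent matrices of size $2a$ and rank $a$, with tautological bundle $E$. *No bundle $Q$ of rank $r$ on $X$ has $c_r(Q)=Nc_r(E)$ with $N\ne0$.*

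Suppose that $Q$ exists. Restrict to $X(\mathbb R)$ and pass to the double cover, which is homotopy equivalent to the oriented Grassmannian of $a$-planes in $\mathbb R^{2a}$. There $Q$ is orientable, and in rational cohomology
$$N\,p_{r/2}(E)=p_{r/2}(Q)=e(Q)^2 .$$
In degrees at most $2r$, this cohomology is the polynomial ring on the Pontryagin classes of $E$. So $p_{r/2}(E)$ is indecomposable, which is a contradiction.

## 6. A Lifting Lemma and a Universal Module

A function from $\mathbb Z^n$ to an abelian group is called *polynomial* if it is a finite sum of terms $\binom{a_1}{j_1}\cdots\binom{a_n}{j_n}v$, with $v$ in the group.

The next lemma adapts a familiar device from topology, in which torsion obstructions are killed by self-maps of the source. In it, all constructions take place in sheaves of spaces on the small Nisnevich site of a noetherian scheme $X$ of finite dimension.

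This $\infty$-topos has homotopy dimension at most $\dim X$ [CM, Section 3]. That is, a sheaf whose stalks are $(\dim X-1)$-connected has a global point. Equivalences can be tested on stalks.

**Lemma 6.1.** *Let $f:B\to\mathcal K$ be a pointed map of sheaves with simply connected stalks, where $\mathcal K$ is an infinite loop object. Suppose that $f$ is a rational equivalence on stalks. Let $z_1,\dots,z_n\in\pi_0\mathcal K(X)$.*

*Then there are an integer $M\ge1$ and elements $b(a)\in\pi_0B(X)$, for $a\in\mathbb Z^n$, such that:*

(1) *$b(0)$ is the base point, and $f(b(a))=M\sum a_kz_k$;*

(2) *for every pointed map $h$ from $B$ to an infinite loop object, the function $a\mapsto h(b(a))$ is polynomial.*

*Proof.* Choose a Nisnevich cover $U\to X$ of finite type on which all the $z_k$ are trivial. Let $Y$ be the wedge of $n$ copies of the unreduced suspension $*\sqcup_U*$, each based at one pole. Then $Y$ has connected stalks. The other poles are global points $\zeta_1,\dots,\zeta_n$. The trivializations define a pointed map $Y\to\mathcal K$ that takes $\zeta_k$ to $z_k$.

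Extend this to a loop map $g:G=\Omega\Sigma Y\to\mathcal K$. Let $\varphi_m=\Omega[m]:G\to G$. Then $\varphi_m\varphi_{m'}=\varphi_{mm'}$, and $g\varphi_m$ is a loop map that takes $\zeta_k$ to $mz_k$.

*Claim.* If $\pi$ is a torsion abelian sheaf and $o\in\widetilde H^q(G,\pi)$, then $\varphi_m^*o=0$ for some $m\ge1$.

Let $C$ be the reduced chain complex of $Y$. By the theorem of James, applied on stalks, the chain algebra of $G$ is the tensor algebra on $C$. The homology of $C$ lies in positive degrees, so
$$\widetilde H^q(G,\pi)=\bigoplus_{l=1}^q\widetilde H^q(Y^{\wedge l},\pi).$$
Each $Y^{\wedge l}$ is a finite colimit of noetherian étale $X$-schemes. Hence these groups are torsion.

The map $\varphi_m$ induces an endomorphism of the tensor algebra, whose linear part on $C$ is multiplication by $m$. So it is triangular with respect to tensor length, with diagonal entries $m^l$.

Let $o_l$ be the nonzero component of $o$ with the largest index, and choose $m$ with $mo_l=0$. Then all components of $\varphi_m^*o$ of index at least $l$ vanish. The claim follows by repetition.

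Now consider the Moore–Postnikov tower
$$B\to\dots\to B_q\to B_{q-1}\to\dots\to B_0=\mathcal K.$$
The fibre $F$ of $f$ is connected, and its homotopy sheaves are abelian and torsion. All terms of the tower have simply connected stalks. So $B_q\to B_{q-1}$ is principal, classified by an element of $\widetilde H^{q+1}(B_{q-1},\pi_qF)$.

By the claim, a pointed map $G\to B_{q-1}$ lifts to $B_q$ after precomposition with some $\varphi_m$. Fix $q>\dim X$. We obtain an integer $M$ and a pointed lift $G\to B_q$ of $g\varphi_M$.

To lift further to $B$, it is convenient to take $q$ larger still. Fix $q>2\dim X$. The fibres of $B\to B_q$ are $q$-connected on stalks. So $\pi_0B(X)\to\pi_0B_q(X)$ is bijective. Let $b(a)$ correspond to the image of $\zeta_1^{a_1}\cdots\zeta_n^{a_n}\in\pi_0G(X)$. This gives (1).

For (2), we may replace the target of $h$ by its $q$-truncation, since this does not change $\pi_0$ of its global points. Then $h$ factors through $B_q$. The resulting map from $G$ to an infinite loop object induces an additive map on the ring $\pi_0\big((\Sigma^\infty_+G)(X)\big)$.

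In this ring, the elements $\zeta_k-1$ come from $\Sigma^\infty G$, whose homotopy sheaves lie in positive degrees. So any product of more than $\dim X$ of them is zero. Assertion (2) now follows from the expansion
$$\zeta_k^{a_k}=\sum_j\binom{a_k}{j}(\zeta_k-1)^j.\qquad∎$$

Fix $r\ge2$, $d\ge1$ and $s\ge1$. Put
$$X'=J_r\times J_d^{\,r-1},$$
and let $P,E_2,\dots,E_r$ be the tautological bundles of the factors. Also put
$$Z_s=\operatorname{Spec}\mathbb Z[x_1,y_1,\dots,x_s,y_s]\Big/\Big(1+\sum_i(x_i^2+x_iy_i+y_i^2)\Big).$$
The scheme $Z_s$ is smooth over $\mathbb Z$. Away from $2$ this follows from Euler's identity. Modulo $2$, the partial derivatives are the $y_i$ and the $x_i$, which have no common zero on $Z_s$.

No residue field of $Z_s$ is formally real. If $-1$ is a sum of $s$ squares in a ring $A$, then $Z_s$ has an $A$-point.

Let $X=X'$ if $r$ is odd, and $X=X'\times Z_s$ if $r$ is even.

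**Proposition 6.2.** *There are an integer $m\ge1$, a class $\xi\in K_0(X')$ and a vector bundle $Q$ of rank $r$ on $X$ such that:*

(1) *$[Q]$ is the pullback of $\xi$, and $\det Q\simeq\det P$;*

(2) *$c_i(\xi)=c_i(P)+m\,c_i(E_i)$ for $2\le i\le r$, both in $\Gamma(X')$ and in $CH(X'_k)$ for every field $k$.*

*Proof.* For an integer $m$, let $\xi(m)\in K_0(X')\otimes\mathbb Q$ be the class of rank $r$ with total Chern class
$$c(P)+m\sum_{i=2}^rc_i(E_i).$$
It is a polynomial in $m$, and $\xi(0)=[P]$. So there are $z_1,\dots,z_r\in\pi_0\mathcal K_r(X)$ with
$$\big(ch_i\,\xi(m)-ch_i\,P\big)_{2\le i\le r}=\sum_{k=1}^rm^kz_k .$$

Restrict the motivic spaces $BGL_r$ and $B\mathbb G_m$ to the small site of $X$. Let $B$ be the fibre of $BGL_r\to B\mathbb G_m$ over $\det P$, pointed by $P$. Its stalks are those of $BSL_r$. By (3.0 a), a global point of $B$ gives a bundle of rank $r$ with determinant $\det P$.

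By (3.1) and the choice of $X$, the map
$$(ch_i-ch_i\,P)_{2\le i\le r}:B\to\mathcal K_r$$
satisfies the hypotheses of (6.1). With $M$ and $b$ as in that lemma, let $Q_t$ be the bundle given by
$$b(t,Mt^2,\dots,M^{r-1}t^r).$$

Then $Q_t$ and $\xi(Mt)$ have the same $ch_1,\dots,ch_r$. So they have the same rational Chern classes in degrees at most $r$. In higher degrees the Chern classes of both are zero. Therefore $[Q_t]=\xi(Mt)$ in $K_0(X)\otimes\mathbb Q$.

It remains to remove torsion. Choose $t_0\geq 1$ such that the polynomial $t\mapsto\xi(Mt_0t)$ has coefficients in $K_0(X')$. By (6.1)(2), applied to the map from $B$ to K-theory, the function
$$t\mapsto[Q_{t_0t}]-\xi(Mt_0t)\in K_0(X)$$
is polynomial. Its values are torsion, and it vanishes at $0$. So it is a finite sum $\sum_{j\ge1}\binom tjv_j$ in which every $v_j$ is torsion. Hence it vanishes for some sufficiently divisible $t\ge1$.

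For this $t$, take $m=Mt_0t$, $\xi=\xi(m)$ and $Q=Q_{t_0t}$. Then (1) holds. The identities in (2) hold rationally, and hence integrally by (5.1 d). ∎

## 7. The Main Theorem and Its Consequences

**Theorem 7.1.** *For all $d\geq 0$ and $s\geq 1$, there is an integer $N=N(d,s)\ge1$ with the following property.*

*Let $A$ be a noetherian ring of dimension at most $d$, and let $P$ be a projective $A$-module of rank $r$. Assume that $r$ is odd, or that $-1$ is a sum of $s$ squares in $A$. Then, for any $y_i\in\Gamma^i(A)$, there is a projective $A$-module $Q$ of rank $r$ with*
$$c_i(Q)=c_i(P)+Ny_i\qquad(1\le i\le r).$$
*If $A$ is smooth over a field, the same holds for $y_i\in CH^i(\operatorname{Spec}A)$. For odd ranks, $N$ can be chosen independently of $s$.*

*Proof.* One argument serves for both kinds of Chern classes. The cases $d=0$ and $r=1$ are trivial.

If $r>d+1$, write $P$ as the sum of a free module and a module whose rank is the odd one of $d,d+1$. Cycles of codimension greater than $d$ vanish, so it suffices to modify the second summand. Thus only finitely many ranks have to be considered, and we may let $N$ depend on $r$.

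We first keep the determinant fixed. Take $m$ as in (6.2), and put $N_0=m\,(r-1)!$. Let $w_2,\dots,w_r$ be cycles of codimensions $2,\dots,r$. By (5.1 b), there are projective $A$-modules $E_i$ of rank $d$ with
$$c_i(E_i)=(r-1)!\,w_i.$$
By (5.1 d) and the hypothesis on $A$, the modules $P,E_2,\dots,E_r$ are the pullbacks of the tautological bundles along a morphism $\operatorname{Spec}A\to X$. Pull back the bundle $Q$ of (6.2). We obtain a module of rank $r$, with determinant $\det P$, whose Chern classes are
$$c_i(P)+N_0w_i\qquad(2\le i\le r).$$

Now put $N=rN_0$. Choose an invertible module $L$ with $c_1(L)=y_1$, and let $P'=P\otimes L^{N_0}$. Then $c_1(P')=c_1(P)+Ny_1$. Also, $c_i(P')-c_i(P)$ is divisible by $N_0$ for every $i$. So there are cycles $w_i$ with
$$c_i(P)+Ny_i=c_i(P')+N_0w_i\qquad(2\le i\le r).$$
Apply the preceding paragraph to $P'$. For odd $r$, the integer $s$ was never used. ∎

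**Corollary 7.2.** *Let $A$, $r$ and $N$ be as in (7.1). Whether $1+x_1+\dots+x_r$ is the total Chern class of a projective module of rank $r$ depends only on the classes of the cycles $x_i$ modulo $N$. In particular, it is such a class whenever all the $x_i$ are divisible by $N$.*

*Proof.* The first assertion restates (7.1). For the second, take $P$ free. ∎

By (5.2), in every even rank the second assertion fails for some smooth real variety, whatever $N$ may be.

Next we extend Murthy's existence theorem from zero cycles to cycles of any codimension.

**Theorem 7.3.** *Let $X=\operatorname{Spec}A$ be a smooth affine variety over an algebraically closed field, and let $P$ be a projective $A$-module of rank $r$. For $1\le i\le r$, let $x_i\in CH^i(X)$ be algebraically equivalent to $c_i(P)$. Then there is a projective $A$-module of rank $r$ with total Chern class $1+x_1+\dots+x_r$.*

*Proof.* The group of algebraically trivial cycle classes is generated by homomorphic images of Jacobians of smooth projective curves. So it is divisible, and $x_i-c_i(P)=Ny_i$ for some $y_i$. Since $-1$ is a square in $A$, (7.1) applies. ∎

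We close with the consequences for complete intersections. Here the unit ideal and the empty subscheme are allowed, and they represent the zero cycle.

**Theorem 7.4.**

(1) *Let $A$, $r$ and $N$ be as in (7.1), with $A$ Cohen–Macaulay. Every element of $N\Gamma^r(A)$ is the cycle of $A/I$ for some locally complete intersection ideal $I$ of height $r$. The ideal $I$ can be chosen to be the image of a projective module of rank $r$ whose first $r-1$ Chern classes vanish.*

(2) *Let $X$ be a smooth affine variety over an algebraically closed field. Every algebraically trivial class in $CH^r(X)$ is the class of a smooth closed subscheme of codimension $r$ that is the zero scheme of a section of a bundle of rank $r$.*

*Proof.* Let $x$ be the given class. By (7.2) in the first case, and by (7.3) in the second, there is a projective module $Q$ of rank $r$ with total Chern class $1+(-1)^rx$.

By [EE], some linear form $Q\to A$ has an image $I$ of height at least $r$. In case (2), Swan's Bertini theorem [Sw] lets us assume in addition that $A/I$ is smooth.

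The ideal $I$ is locally generated by $r$ elements, and $A$ is Cohen–Macaulay. So $I$ is a locally complete intersection ideal. The cycle of $A/I$ is therefore $(-1)^rc_r(Q)=x$. ∎
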